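\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\pt}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hil}{\mathsf{H}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}
\title[The Harmonic Calogero--Moser Derivative NLS]{Periodicity and Classification of Solitons for the\\ Harmonic Calogero--Moser Derivative NLS}
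\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dynamics of the Calogero--Moser derivative NLS in a harmonic trap,
$$
\ii\pt_t\psi=-\pt_{xx}\psi+x^2\psi-\big((-\Delta)^{1/2}|\psi|^2\big)\psi+\tfrac14|\psi|^4\psi ,
$$
in the energy space, without any smallness, symmetry or chirality assumption. A solution of mass $M$ either has lifespan at most $\pi/2$, which is possible exactly when $M>2\pi$, or it satisfies $\psi(t+\pi/2,x)=e^{\ii(M-\pi)/2}\psi(t,-x)$. We find all solitons in closed form. Those of mass $M$ correspond to the pairs of integers $0\le k<M/2\pi<l$ with $kl$ even, and all are orbitally stable. A ground state exists if and only if $M\notin2\pi\N$, and it is unique up to phase. For $M<2\pi$ the flow is globally conjugate to that of the linear harmonic oscillator, up to a phase. The solutions of the nonlocal Liouville equation with curvature $e^{-x^2}$, studied by Ahrend and Lenzmann, form the branch $(k,l)=(0,1)$.
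\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper is about the equation
\be\tag{CM}\label{CM}
\ii\pt_t\psi=-\pt_{xx}\psi+x^2\psi-\big(|D||\psi|^2\big)\psi+\tfrac14|\psi|^4\psi,\qquad x\in\R,
\ee
where $D=-\ii\pt_x$. It was obtained formally in \cite{ABW,AGK} as a continuum limit of Calogero--Moser particles in a harmonic trap. With $\Hil$ the Hilbert transform, the mass and the energy are
$$
M(\psi)=\int_\R|\psi|^2\,dx,\qquad
\EE(\psi)=\frac12\int_\R\Big|\pt_x\psi+x\psi+\frac12\Hil(|\psi|^2)\psi\Big|^2dx .
$$
They are defined on the energy space $\Sigma=\{\psi\in H^1(\R):x\psi\in L^2(\R)\}$.

Ahrend and Lenzmann \cite{AL} observed that a positive function $v$ has zero energy precisely when $w=x^2+2\log v$ solves the \textbf{nonlocal Liouville equation}
\be\label{Liou}
(-\Delta)^{1/2}w=e^{-x^2}e^w\quad\mbox{in $\R$}.
\ee
For a class of curvature functions containing $e^{-x^2}$, they proved that solutions of finite total curvature are determined by $w(0)$. They also showed that the total curvature, which here is $M(v)$, is less than $2\pi$. This describes the ground states of \eqref{CM} with zero energy. It does not reach ground states of larger mass, excited states, or the evolution.

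Much more is known without the potential $x^2$. For chiral data, G\'erard and Lenzmann \cite{GL} found a Lax pair, the threshold mass $2\pi$ and the multi-solitons. Killip, Laurens and Vi\c{s}an \cite{KLV} proved an explicit formula and well-posedness in the Hardy space below the threshold. Above the threshold, unbounded solutions were found in \cite{HK} and finite time blowup in \cite{KKK}. Soliton resolution is the subject of \cite{KK}. On the other hand, it is classical that finitely many repelling Calogero--Moser particles in a harmonic trap always move periodically \cite{Ad,OP}. We show that this property survives for the focusing equation \eqref{CM} at every mass, and that blowup is the only obstruction.

A \emph{solution} on an interval $I$ is a function in $C(I;L^2)\cap L^\infty_{\rm loc}(I;\Sigma)$ which satisfies \eqref{CM} in the sense of distributions. Weak convergence of measures is tested against bounded continuous functions. For $\psi\in\Sigma$ we put $L_\psi f=Df-\frac{\ii}{2}\psi\Hil(\bar\psi f)$.

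\begin{thm}[\textbf{Periodicity}]\label{T1}
Let $\psi_0\in\Sigma$ have mass $M$. There is a unique maximal solution $\psi$ of \eqref{CM} with $\psi(0)=\psi_0$. It belongs to $C(I;\Sigma)$, where $I$ is its interval of existence, and it conserves $M$ and $\EE$.
\begin{enumerate}
\item[(i)] \textbf{Dichotomy:} Either $I=\R$ and
\be\label{per}
\boxed{\psi\big(t+\tfrac\pi2,x\big)=e^{\ii(M-\pi)/2}\,\psi(t,-x)}
\ee
for all $t,x\in\R$, or $I$ has length at most $\pi/2$. In the second case, $|\psi(t)|^2dx$ converges weakly at each endpoint of $I$ to a measure with at least one atom, and every atom has mass $2\pi$.
\item[(ii)] \textbf{Criterion:} We have $I=\R$ if and only if none of the self-adjoint operators $\cos(2t)\,x+\sin(2t)L_{\psi_0}$, $t\in\R$, has an eigenvalue. This is always so if $M\le2\pi$. For each $M>2\pi$ both alternatives occur.
\item[(iii)] \textbf{Stability:} The set $\mathcal G$ of data with $I=\R$ is open in $\Sigma$. If $\psi_0^j\to\psi_0$ in $\Sigma$ and $\psi_0\in\mathcal G$, then
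$\sup_{t\in\R}\inf_{\theta\in\R}\|\psi^j(t)-e^{\ii\theta}\psi(t)\|_\Sigma\to0$.
\end{enumerate}
\end{thm}

A \emph{soliton} with frequency $\omega\in\R$ is a function $Q\in\Sigma\setminus\{0\}$ such that $e^{-\ii\omega t}Q$ solves \eqref{CM}, that is,
\be\label{sol}
-Q''+x^2Q-\big(|D||Q|^2\big)Q+\tfrac14|Q|^4Q=\omega Q .
\ee
Let $H_n=(-1)^ne^{x^2}\pt_x^ne^{-x^2}$ be the Hermite polynomials, and let
$$
F_s(z)=\int_0^\infty t^se^{-t^2/4+\ii zt}\,dt\qquad(s>-1).
$$

\begin{thm}[\textbf{Classification of Solitons}]\label{T2}
Let $M=2\pi\mu>0$. Up to constant phases, the solitons of mass $M$ are in one-to-one correspondence with the pairs of integers
$$
0\le k<\mu<l\quad\mbox{with $kl$ even}.
$$
Put $\alpha=\frac{\mu-k}{l-k}$ and $\nu=k+l-\mu$. The soliton belonging to $(k,l)$ is
\be\label{Q}
Q_{k,l}=\frac{\big(2^{\nu+2}\sqrt\pi\,\Gamma(\nu+1)\,\alpha(1-\alpha)\big)^{1/2}\,(H_kH_l'-H_k'H_l)\,e^{-x^2/2}}
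{\big|(F_\nu'+2xF_\nu)H_kH_l-F_\nu\big(\alpha H_k'H_l+(1-\alpha)H_kH_l'\big)\big|}.
\ee
Its frequency and energy are
\be\label{omE}
\omega=2(k+l)-1-\frac M\pi,\qquad \EE(Q_{k,l})=(k+l-1)M-2\pi kl .
\ee
\end{thm}

\begin{thm}[\textbf{Ground States}]\label{T3}
Let $M>0$ and $k=\lfloor M/2\pi\rfloor$. Then
$$
\inf\{\EE(\psi):\psi\in\Sigma,\ M(\psi)=M\}=2kM-2\pi k(k+1).
$$
If $M\notin2\pi\N$, then up to phase $Q_{k,k+1}$ is the only minimizer, and also the only soliton of mass $M$ without zeros. If $M\in2\pi\N$, there is no minimizer, and every soliton of mass $M$ has a zero.
\end{thm}

Below the threshold, periodicity comes from a nonlinear version of the Hermite expansion. Let $\mathfrak h$ be the space of complex sequences with $\sum_{n\ge0}(1+n)|\zeta_n|^2<\infty$.

\begin{thm}[\textbf{Global Linearization}]\label{T4}
There is a homeomorphism
$$
\Phi:\{\psi\in\Sigma:M(\psi)<2\pi\}\to\Big\{\zeta\in\mathfrak h:\sum|\zeta_n|^2<2\pi\Big\},\qquad\psi\mapsto(\zeta_n)_{n\ge0},
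$$
such that $M=\sum|\zeta_n|^2$, $\EE=\sum n|\zeta_n|^2$, and, along every solution of \eqref{CM},
$$
\zeta_n(t)=e^{-\ii(2n+1-M/\pi)t}\,\zeta_n(0).
$$
\end{thm}

Theorem \ref{T1} also identifies the scattering operator of the equation without trap.

\begin{cor}
Let $\varphi\in C(\R;\Sigma)$ solve \eqref{CM} with the term $x^2\psi$ removed. If $e^{-\ii s\pt_{xx}}\varphi(s)\to\varphi_\pm$ in $\Sigma$ as $s\to\pm\infty$, then $\varphi_+=e^{\ii M/2}\varphi_-$. Every datum in $\Sigma$ with $M\le2\pi$ generates such a solution.
\end{cor}

\begin{remarks*}
1) By Theorem \ref{T1} (iii), every soliton is orbitally stable, including all excited states.

2) The parity condition in Theorem \ref{T2} is arithmetic. The analysis shows that a pair $(k,l)$ occurs exactly when $H_k$ and $H_l$ have no common zero. An irreducibility theorem of Schur decides when this is the case.

3) The lens transform relates the local Cauchy theory and the blowup statements in Theorem \ref{T1} to the equation without trap, where the role of the mass $2\pi$ is known from the works cited above. The main point of Theorem \ref{T1} is \eqref{per}. We do not study whether $\mathcal G$ is dense or whether $\Phi$ can be chosen symplectic.
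\end{remarks*}

\subsection*{Comments on the Proofs}
Everything rests on the operator $A_\psi=x+\ii L_\psi$, for which $\EE(\psi)=\frac12\|A_\psi\psi\|^2$. It satisfies the canonical commutation relation up to rank one:
$$
[A_\psi,A_\psi^*]=2-\tfrac1\pi\,\psi\otimes\psi,\qquad(\psi\otimes\psi)f=\ip f\psi\psi .
$$
We prove a converse in the spirit of the Stone--von Neumann theorem. An abstract pair $(A,u)$ with this relation and of index one comes from a function $\psi$, unique up to phase, unless $\Re A$ has an eigenvalue. The flow of \eqref{CM} becomes the rotation $A\mapsto e^{-2\ii t}A$, which gives periodicity. Solitons are the fixed points of the rotation, and these turn out to be weighted shifts on a tree with at most three legs.

Several ingredients have known models. Rank-one commutation relations and the rotation of matrices are the classical way to solve the particle system \cite{KKS,OP}. For the equation without trap, the Lax operator and the quantization by $2\pi$ go back to \cite{GL}, and the Lax pair for non-chiral data is from \cite{KKK}. Lemma \ref{Lric} is a scalar form of Mourre's differential inequality \cite{Mo}. The construction of $\Phi$ from spectral gaps follows the scheme of G\'erard and Kappeler \cite{GK} for the periodic Benjamin--Ono equation. A related spectral analysis of the Calogero--Sutherland equation on the torus is due to Badreddine \cite{Ba}.

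\subsection*{Relation to the Nonlocal Liouville Equation}
Let $w$ solve \eqref{Liou} with finite total curvature $\Lambda$. By \cite[Section 4]{AL}, the function $v=e^{(w-x^2)/2}$ lies in $H^1$, is bounded by $Ce^{-x^2/2}$, and has zero energy. Theorem \ref{T3} gives $v=Q_{0,1}$ with $M=\Lambda$. Thus $\Lambda$ determines $w$. This answers the question in Remark 2 after Theorem 2 of \cite{AL} for the curvature $e^{-x^2}$; other curvatures are not treated here. The density $Q_{0,1}^2$ has the form of the Askey--Wimp weight \cite{AW} with a negative parameter.

\section{Preliminaries}

Inner products are linear in the first argument. The Hilbert transform has symbol $-\ii\operatorname{sgn}\xi$, so $\Hil^*=-\Hil$ and $\Hil\pt_x=|D|$. We use the classical identities
\be\label{cot}
\Hil(f\,\Hil g+g\,\Hil f)=\Hil f\,\Hil g-fg,\qquad
2\Re\ip{\Hil g}{xg}=\frac1\pi\Big|\int_\R g\Big|^2,
\ee
the second one for $g,xg\in L^2$. Let $T_0=-\pt_{xx}+x^2$ and $a=\pt_x+x$, and let $h_n$ be the normalized Hermite functions. We write $\Sigma^s$ for the domain of $T_0^{s/2}$ and $\Sigma^{-s}$ for its dual, so that $\Sigma=\Sigma^1$. For $\psi\in\Sigma$ we set
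$$
V_\psi f=\tfrac12\psi\Hil(\bar\psi f),\qquad A_\psi=a+V_\psi,\qquad
T_\psi f=T_0f-\psi|D|(\bar\psi f)+\tfrac14|\psi|^4f .
$$
Then \eqref{CM} reads $\ii\pt_t\psi=T_\psi\psi$.

Since $H^1$ is an algebra preserved by $\Hil$, the skew-adjoint operator $V_\psi$ is bounded on $\Sigma$, $L^2$ and $\Sigma^{-1}$. Hence $A_\psi,A_\psi^*:\Sigma^s\to\Sigma^{s-1}$ are bounded for $s=-1,0,1,2$. The symmetric operators $T_\psi-T_0$ and $A_\psi^*A_\psi-a^*a$ are bounded from $\Sigma$ to $L^2$. So $T_\psi$ and $A_\psi^*A_\psi$ are self-adjoint on $\Sigma^2$, bounded below, and have compact resolvent. Also $T_\psi:\Sigma^s\to\Sigma^{s-2}$ is bounded for $s=0,1,2$. All these bounds are uniform on bounded subsets of $\Sigma$.

\subsection{Triples and Reconstruction}

\begin{defi}
A \emph{triple} $(\HH,A,u)$ consists of a Hilbert space $\HH$, a closed densely defined operator $A$ and a vector $u$ with the following properties. The operators $A$ and $A^*$ have the same domain $\DD$, which contains $u$ and embeds compactly into $\HH$ for the graph norm. The index $\dim\ker A-\dim\ker A^*$ is $1$. Finally,
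\be\label{ccr}
\|A^*f\|^2-\|Af\|^2=2\ip{Cf}f\quad\mbox{for $f\in\DD$},\qquad C=1-\tfrac1{2\pi}u\otimes u .
\ee
Two triples are \emph{equivalent} if a unitary map carries one operator and vector to the other.
\end{defi}

We write $A=X+\ii L$ with $X,L$ symmetric on $\DD$. The left side of \eqref{ccr} is $-4\Re\ip{\ii Lf}{Xf}$. By polarization, \eqref{ccr} is therefore equivalent to
\be\label{ccr2}
\ip{Lf}{Xg}-\ip{Xf}{Lg}=\ii\ip{Cf}g\qquad(f,g\in\DD).
\ee
By \eqref{cot} and the stability of the index under compact perturbations, $(L^2,A_\psi,\psi)$ is a triple for every $\psi\in\Sigma$, with $X=x$ and $L=L_\psi$. We call it the \emph{triple of $\psi$}. Taking $f=\psi$ in \eqref{ccr} gives
\be\label{E}
E(\psi):=\|L_\psi\psi\|^2+\|x\psi\|^2=2\EE(\psi)+M(\psi)-\frac{M(\psi)^2}{2\pi}.
\ee

\begin{lem}\label{Lric}
In any triple, $X$ is essentially self-adjoint on $\DD$. Let $\sigma$ be its spectral measure with respect to $u$, and let $m(z)=\int\frac{d\sigma(x)}{x-z}$. Then, with $c_0=2\|Lu\|$,
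\be\label{ric}
\Big|m'(z)-\frac{m(z)^2}{2\pi}\Big|\le c_0\Big(\frac{\Im m(z)}{\Im z}\Big)^{1/2}\qquad\mbox{for $\Im z>0$}.
\ee
\end{lem}

\begin{proof}
Let $K=A^*A+1$ and $\|f\|_\DD=\|K^{1/2}f\|$. For $f\in\operatorname{dom}K$ we have $Af\in\DD$, and the polarized form of \eqref{ccr} gives
$\ip{A^*Af}{A^*f}=\ip{Af}{A^*Af}+2\ip{CAf}f$. Hence
$$
|\Im\ip{Xf}{Kf}|=|\Im\ip{CAf}f|\le c\|f\|_\DD^2 .
$$
Let $g\in\DD$, $y>c$ and $\eps>0$. By the Lax--Milgram lemma, there is $f_\eps\in\operatorname{dom}K$ with $(y\pm\ii X+\eps K)f_\eps=g$. Pairing with $Kf_\eps$ yields
$$
(y-c)\|f_\eps\|_\DD^2+\eps\|Kf_\eps\|^2\le\|g\|_\DD\|f_\eps\|_\DD .
$$
A weak limit as $\eps\to0$ shows that $(y\pm\ii X)\DD\supset\DD$. So $X$ is essentially self-adjoint. We denote its closure by $X$ as well. For $z=\ii y$, the vectors $f=(X-z)^{-1}u$ and $g=(X-\bar z)^{-1}u$ lie in $\DD$, and \eqref{ccr2} becomes
$$
\ip f{Lu}-\ip{Lu}g=\ii\Big(m'(z)-\frac{m(z)^2}{2\pi}\Big).
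$$
Both sides are analytic in $z$, so this holds whenever $\Im z>0$. It remains to note that $\|f\|^2=\|g\|^2=\Im m(z)/\Im z$.
\end{proof}

\begin{lem}\label{Latom}
Let $\sigma$ be a finite positive measure satisfying \eqref{ric} for some $c_0$. Then every atom of $\sigma$ has mass $2\pi$. If there is no atom, then $\sigma$ has a bounded density.
\end{lem}

\begin{proof}
Let $c=\sigma(\{x_0\})$ and $z=x_0+\ii y$. As $y\downarrow0$ we have $ym(z)\to\ii c$ and $y^2m'(z)\to-c$. Multiplying \eqref{ric} by $y^2$ gives $c=c^2/2\pi$.

Next, \eqref{ric} implies $|m'|/(1+|m|^2)\lesssim1+(\Im z)^{-1/2}$. Join two points of the strip $0<\Im z\le1$ at distance $d\le1$ by moving up by $d$, across, and down by $d$. This shows that their images have chordal distance $O(\sqrt d)$. So $m$ extends to a uniformly continuous map from the closed strip to the Riemann sphere. Since $m(x+\ii y)\to0$ as $|x|\to\infty$ for each $y>0$, it follows that $m\to0$ at infinity in the closed strip.

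If $m$ is unbounded, we must therefore have $m(x_0)=\infty$ for some real $x_0$. Then $p(y)=1/m(x_0+\ii y)$ satisfies $p(0)=0$ and
$|p'|\le\frac1{2\pi}+c_0|p|^{3/2}y^{-1/2}$. Gronwall's lemma gives $|p(y)|\lesssim y$ for small $y$, so $x_0$ is an atom. Thus $m$ is bounded when there are no atoms, and so is the density $\frac1\pi\Im m(\cdot+\ii0)$ of $\sigma$.
\end{proof}

\begin{prop}[Reconstruction]\label{Prec}
For a triple, the following are equivalent: {\rm(a)} $\sigma$ has no atom; {\rm(b)} $X$ has no eigenvalue; {\rm(c)} the triple is equivalent to the triple of some $\psi\in\Sigma$.

Moreover, any equivalence between the triples of two functions $\psi,\varphi\in\Sigma$ is multiplication by a constant.
\end{prop}

\begin{proof}
Clearly (c) implies (b), and (b) implies (a). Assume (a). By Lemma \ref{Latom}, the formula $Jg=g(X)u$ defines a bounded operator $J:L^2(\R)\to\HH$. Put $V=\frac12J\Hil J^*$. For $f\in\DD$, the function $g=J^*f$ satisfies $xg=J^*Xf\in L^2$ and $\int g=\ip fu$. So \eqref{cot} gives $2\Re\ip{Vf}{Xf}=\frac1{2\pi}|\ip fu|^2$. For $B=A-V$ it follows that
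$$
\|B^*f\|^2-\|Bf\|^2=-4\Re\ip{(\ii L-V)f}{Xf}=2\|f\|^2 ,
$$
that is, $BB^*=B^*B+2$. In particular $\ker B^*=0$. As $V:\DD\to\HH$ is compact, $B$ has index $1$, so $\dim\ker B=1$.

The operator $B^*B$ has compact resolvent. For $\lambda>0$, the operator $B$ maps $\ker(B^*B-\lambda)$ bijectively onto $\ker(B^*B-\lambda+2)$. Hence there is an orthonormal basis with $Be_n=\sqrt{2n}\,e_{n-1}$. The unitary map $W:e_n\mapsto h_n$ satisfies $WBW^*=a$, and thus $WXW^*=x$. With $\psi=Wu\in\Sigma$ we get $WJg=g\psi$ and $WVW^*=V_\psi$. This proves (c).

Now let $W$ be an equivalence between the triples of $\psi$ and $\varphi$. It commutes with $x$, so it is multiplication by a function of modulus one. Since $W\psi=\varphi$, we get $WV_\psi W^*=V_\varphi$. Therefore $W$ commutes with $a$. So $Wh_0$ is a multiple of $h_0$, and $W$ is constant.
\end{proof}

\subsection{Compactness}
Let $\Hil_\eps=\Hil e^{\eps\pt_{xx}}$ for $\eps\ge0$, and let $\delta_r(\psi)=\sup_x\int_x^{x+r}|\psi|^2$. Summing the Gagliardo--Nirenberg inequality over intervals of length $r$, and using the $L^3$ bound for $\Hil$, we find
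$$
\|\Hil_\eps(|\psi|^2)\psi\|\lesssim\|\psi\|_{L^6}^3\lesssim\delta_r(\psi)\big(\|\psi'\|+r^{-1}\|\psi\|\big).
$$
Hence there is an absolute constant $\delta_*>0$ such that
\be\label{coer}
\delta_r(\psi)\le4\delta_*\quad\Longrightarrow\quad
\|\psi'\|\le2\big\|\psi'+\tfrac12\Hil_\eps(|\psi|^2)\psi\big\|+r^{-1}\|\psi\| .
\ee
We will also use that weak convergence to a measure without atoms implies uniform convergence of the distribution functions.

\begin{lem}\label{Lcomp}
Let $\psi_j\in\Sigma$ have bounded mass and energy.
\begin{enumerate}
\item[(i)] Along a subsequence, $|\psi_j|^2dx$ converges weakly to a measure whose atoms all have mass $2\pi$. If the limit has no atom, the subsequence is bounded in $\Sigma$.
\item[(ii)] If $\psi_j\rightharpoonup\psi$ in $\Sigma$ and $\EE(\psi_j)\to\EE(\psi)$, then $\psi_j\to\psi$ in $\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{E}, the measures are tight and satisfy \eqref{ric} with a common constant. That inequality passes to weak limits, so Lemma \ref{Latom} applies. If there is no atom, then $\delta_r(\psi_j)\le\delta_*$ for some $r$ and all large $j$, and we use \eqref{coer}.

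In (ii) we have $\psi_j\to\psi$ in $L^2\cap L^\infty$, so $V_{\psi_j}\to V_\psi$ in operator norm on $L^2$. Then $A_{\psi_j}\psi_j\to A_\psi\psi$ weakly, with convergence of the norms. Hence $a\psi_j\to a\psi$ in $L^2$.
\end{proof}

\section{Periodicity}

Here we prove Theorem \ref{T1} and the Corollary. An algebraic identity and the construction of local solutions are postponed to the appendix.

\subsection{The Flow Is a Rotation}

\begin{prop}\label{Prot}
Let $\psi$ be a solution on $I\ni0$. For each $f_0\in L^2$, the linear equation
\be\label{lin}
\ii\pt_tf=T_{\psi(t)}f,\qquad f(0)=f_0,
\ee
has a unique weakly continuous $L^2$-valued solution $f(t)=U(t)f_0$. The operators $U(t)$ are unitary, and
\be\label{rot}
A_{\psi(t)}=e^{-2\ii t}\,U(t)A_{\psi(0)}U(t)^*,\qquad\psi(t)=U(t)\psi(0).
\ee
Moreover $\psi\in C(I;\Sigma)$, mass and energy are conserved, and $\psi$ is determined by $\psi(0)$.
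\end{prop}

\begin{proof}
We may assume that $I$ is compact. We drop the index $\psi(t)$ and write a dot for $\pt_t$. The Galerkin approximations of \eqref{lin} in $\operatorname{span}(h_0,\dots,h_n)$ conserve the $L^2$ norm. A weak limit gives a solution, and every solution has $\dot f\in L^\infty(I;\Sigma^{-2})$.

We have $\dot\psi\in L^\infty(I;\Sigma^{-1})$. By Lemma \ref{Llax} and its adjoint,
$$
\dot A=-\ii[T,A]-2\ii A,\qquad \pt_t(A^*A)=-\ii[T,A^*A],
$$
the second identity as maps from $\Sigma^2$ to $\Sigma^{-2}$. Let $R_\eps=(1+\eps A^*A)^{-1}$. It maps $L^2$ to $\Sigma^2$ and $\Sigma^{-2}$ to $L^2$, and the last identity gives $\dot R_\eps=-\ii[T,R_\eps]$ on $L^2$. So for any solution $f$ of \eqref{lin},
$$
\pt_t(R_\eps f)=-\ii T R_\eps f,\qquad R_\eps f\in L^\infty(I;\Sigma^2).
$$
To justify the product and chain rules here, mollify $\psi$ and $f$ in time. The mollifications of $\psi,\dot\psi,f,\dot f$ converge boundedly and for almost every $t$ in $\Sigma,\Sigma^{-1},L^2,\Sigma^{-2}$, respectively. Each term is continuous in these norms.

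Since $\psi\in C(I;L^\infty)$, the compact operator $R_\eps$ on $L^2$ is norm continuous in $t$. Thus $R_\eps f\in C(I;L^2)$, and its norm is constant because $T$ is symmetric on $\Sigma^2$. Letting $\eps\to0$, we see that $\|f(t)\|$ is constant. This proves uniqueness for \eqref{lin}. It also proves unitarity, since \eqref{lin} can be solved from any initial time.

We have also shown that $U(t)R_\eps(0)=R_\eps(t)U(t)$. So $U(t)$ maps $\Sigma^2$ onto itself, with bounds uniform in $t$. For $f_0\in\Sigma^2$, the equation for $\dot A$ shows in the same way that $e^{2\ii t}Af$ solves \eqref{lin}. As $\Sigma^2$ is a core for $A$, the first identity in \eqref{rot} follows. The second holds because $\psi$ solves \eqref{lin}.

Conservation of $M$ and $\EE$ follows from \eqref{rot}. Continuity in $\Sigma$ then follows from Lemma \ref{Lcomp} (ii). If $\tilde\psi$ is another solution with the same datum, then \eqref{rot} and Proposition \ref{Prec} give $\tilde\psi(t)=c(t)\psi(t)$ with $|c(t)|=1$. Thus $T_{\tilde\psi}=T_\psi$, and $\tilde\psi=\psi$ by uniqueness for \eqref{lin}.
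\end{proof}

\subsection{The Phase After Half a Period}
Let $Pf(x)=f(-x)$.

\begin{lem}\label{Lphase}
If $\psi$ is a solution on $[0,\pi/2]$, then $U(\pi/2)=e^{\ii(M-\pi)/2}P$.
\end{lem}

\begin{proof}
We have $PA_\psi P=-A_{P\psi}$. By \eqref{rot}, the operator $U(\pi/2)P$ is an equivalence between the triples of $P\psi(0)$ and $\psi(\pi/2)$. Hence $U(\pi/2)=cP$ with a constant $c$.

To find $c$, we send a fast wave packet across the trap. Let
$$
\phi(t,x)=e^{-\ii tT_0}\big(h_0(\cdot+R)\big)(x)=e^{\ii\beta(t)}e^{\ii Rx\sin2t}\,h_0(x+R\cos2t),
$$
where $R>0$ and $\beta$ is real. Note that $\phi(\pi/2)=e^{-\ii\pi/2}P\phi(0)$. Put $\rho=|\psi|^2$ and $g=\exp\big(\frac\ii2\int_{-\infty}^x\rho\big)$. From $\pt_t\rho=-2\pt_x\Im(\bar\psi\psi_x)$ we get $\ii g_t=\Im(\bar\psi\psi_x)g$. Using $2g_x\phi_x=-\rho gD\phi$, we compute
$$
(\ii\pt_t-T_\psi)(g\phi)=\Big(\ii g_t+g_{xx}-\tfrac14\rho^2g+\psi D(\bar\psi g)\Big)\phi+\psi\,(|D|-D)(\bar\psi g\phi).
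$$
The bracket is $O(|\psi|+|\psi_x|)$. For $\xi\ge0$ and $h\in H^1$ we have $\|(|D|-D)(e^{\ii\xi x}h)\|\le2\|h'\|$. Since $\sin2t\ge0$, the $L^2$ norm of the right side is therefore bounded by a constant times
$$
\big\|(|\psi|+|\psi_x|)\,(h_0+|h_0'|)(\cdot+R\cos2t)\big\| .
$$
This is bounded uniformly in $R$ and $t$, and it tends to $0$ as $R\to\infty$ for each $t\neq\pi/4$. By Duhamel's formula,
$U(\pi/2)(g\phi)(0)-(g\phi)(\pi/2)\to0$ in $L^2$. Finally, $g\to1$ as $x\to-\infty$ and $g\to e^{\ii M/2}$ as $x\to+\infty$. Hence $c=e^{\ii M/2}e^{-\ii\pi/2}$.
\end{proof}

\subsection*{Proof of Theorem \ref{T1}}
Lemma \ref{Lloc} and Proposition \ref{Prot} give a unique maximal solution on an open interval $I$, with the stated regularity and conservation laws.

\smallskip
\textbf{Step 1: Lifespan and dichotomy.} For every $t\in\R$, the triple $(L^2,e^{-2\ii t}A_{\psi_0},\psi_0)$ has real part
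$X_t=\cos(2t)\,x+\sin(2t)L_{\psi_0}$. Let $\sigma_t$ be its spectral measure. Since $\Sigma$ is a common core, $X_t$ depends continuously on $(t,\psi_0)\in\R\times\Sigma$ in the strong resolvent sense. So $\sigma_t$ is weakly continuous in $(t,\psi_0)$.

Let $Z$ be the set of $t$ for which $\sigma_t$ has an atom. By Proposition \ref{Prec}, it is also the set of $t$ for which $X_t$ has an eigenvalue. It is $\pi/2$-periodic because $X_{t+\pi/2}=-X_t$. By \eqref{rot}, we have $\sigma_t=|\psi(t)|^2dx$ for $t\in I$, so $I\cap Z=\emptyset$.

Every finite endpoint $t_*$ of $I$ lies in $Z$. Otherwise there would be $r>0$ with $\delta_r(\psi(t))\le\delta_*$ for $t$ near $t_*$, and Lemma \ref{Lloc} would extend $\psi$ beyond $t_*$. Thus $I=\R$ if $Z=\emptyset$, and $I$ has length at most $\pi/2$ otherwise. Together with Lemmas \ref{Latom} and \ref{Lphase}, this proves (i) and the first sentence of (ii).

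\smallskip
\textbf{Step 2: The threshold.} If $M<2\pi$, then $Z=\emptyset$ by Lemma \ref{Latom}. Suppose that $M=2\pi$ and $t\in Z$. Then $\sigma_t$ is a point mass, so $\psi_0$ is an eigenvector of $X_t$, and $\sin2t\ne0$. For $\rho=|\psi_0|^2$ this gives $\rho'=-\Hil(\rho)\rho$. Hence
$$
\log\rho(x)=c-\frac1\pi\int\log|x-y|\,\rho(y)\,dy\ge c'-2\log(1+|x|),
$$
which contradicts $x\psi_0\in L^2$.

Let $M>2\pi$. Theorem \ref{T2} provides global solutions of mass $M$; its proof does not use the present step. To obtain blowup, we perturb the soliton $S=\sqrt2/(x+\ii)$ of \cite{GL}, as in \cite{HK}. Let $\Pi$ be the projection onto the Hardy space $L^2_+$. We have $\|S\|^2=2\pi$ and $DS=S\,\Pi|S|^2$. Hence
$$
\ip{(D-u\Pi\bar u)S}S<0
$$
for $u=\sqrt{M/2\pi}\,S$. By approximation in $H^1$, this also holds for some Schwartz function $u\in L^2_+$ of mass $M$. The operator $D-u\Pi\bar u$ is reduced by $L^2_+$ and has essential spectrum $[0,\infty)$ there. So it has a negative eigenvalue. Put $g=\exp(\frac\ii2\int_{-\infty}^x|u|^2)$ and $\psi_0=\bar gu\in\Sigma$. Then $gL_{\psi_0}\bar g=D-u\Pi\bar u$, and therefore $\pi/4\in Z$.

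\smallskip
\textbf{Step 3: Stability.} Let $\psi_0^j\to\psi_0\in\mathcal G$. For any convergent sequence $t_j\to t$, the measures $\sigma^j_{t_j}$ converge weakly to $\sigma_t$, which has no atom. Since atoms have mass $2\pi$, it follows that $\psi_0^j\in\mathcal G$ for large $j$. By Lemma \ref{Lcomp} (i), the solutions $\psi^j$ are bounded in $L^\infty([0,\pi];\Sigma)$. By \eqref{CM} they are uniformly Lipschitz with values in $\Sigma^{-1}$, and so they are precompact in $C([0,\pi];L^2)$. Each limit point is a solution, and hence equals $\psi$. Lemma \ref{Lcomp} (ii), applied to $\psi^j(t_j)$, gives convergence in $C([0,\pi];\Sigma)$. Now (iii) follows from \eqref{per}. \hfill$\Box$

\subsection*{Proof of the Corollary}
We use the lens transform; see \cite{Ca}. For $|t|<\pi/4$ and $s=\frac12\tan2t$, put
$$
\varphi(s,y)=(\cos2t)^{1/2}\,e^{\frac\ii4y^2\sin4t}\,\psi(t,y\cos2t).
$$
Equivalently, $e^{-\ii s\pt_{xx}}\varphi(s)=e^{\ii tT_0}\psi(t)$. Under this change of variables the potential $-|D||\psi|^2+\frac14|\psi|^4$ acquires the factor $\cos^22t=dt/ds$. So $\varphi$ solves the equation without trap on $\R$ exactly when $\psi$ solves \eqref{CM} on $(-\pi/4,\pi/4)$.

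If the limits $\varphi_\pm$ exist, then $\psi$ is bounded in $\Sigma$ on this interval, and it is global by Theorem \ref{T1} (i). Conversely, if $\psi$ is global, the limits exist and equal $e^{\pm\ii\pi T_0/4}\psi(\pm\pi/4)$. By \eqref{per} we have $\psi(\pi/4)=e^{\ii M/2}e^{-\ii\pi T_0/2}\psi(-\pi/4)$, which is the claim. \hfill$\Box$

\section{Classification of Solitons}

From now on we normalize a triple by $b=A/\sqrt2$ and $v=u/\sqrt{2\pi}$, so that
\be\label{bb}
bb^*=b^*b+1-v\otimes v,\qquad X=(b+b^*)/\sqrt2 .
\ee
For the triple of $\psi$ we have $\|v\|^2=\mu=M/2\pi$ and $\EE(\psi)=2\pi\|bv\|^2$.

\subsection{The Model Triples}
Let $0\le k<\mu<l$ with $k,l$ integers, and let $\alpha,\nu$ be as in Theorem \ref{T2}. Take an orthonormal basis made of three legs,
$$
e^k_0,\dots,e^k_{k-1};\qquad e^l_0,\dots,e^l_{l-1};\qquad p_0,p_1,p_2,\dots,
$$
where the first leg is empty if $k=0$. Define
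\be\label{model}
\begin{gathered}
be^n_j=\sqrt j\,e^n_{j-1}\quad(n=k,l),\qquad bp_0=w,\qquad bp_j=\sqrt{\nu+j}\,p_{j-1}\quad(j\ge1),\\
w=\sqrt{\alpha k}\,e^k_{k-1}-\sqrt{(1-\alpha)l}\,e^l_{l-1},\qquad
v=\sqrt{(1-\alpha)k}\,e^k_{k-1}+\sqrt{\alpha l}\,e^l_{l-1}.
\end{gathered}
\ee
Then $\|v\|^2=\mu$, $\|w\|^2=\nu$, and $v\otimes v+w\otimes w$ is diagonal with entries $k,l$. So \eqref{bb} holds. The kernels of $b$ and $b^*$ have dimensions $2$ and $1$ if $k\ge1$, and $1$ and $0$ if $k=0$. Thus the closure of $b$ defines a triple, which we call $\mathcal M_{k,l}$.

\begin{prop}\label{Pmodel}
The triple of any soliton $Q$ of mass $2\pi\mu$ is equivalent to $\mathcal M_{k,l}$ for some integers $0\le k<\mu<l$.
\end{prop}

\begin{proof}
We will use repeatedly that no nonzero finite-dimensional subspace is invariant under both $b$ and $b^*$. This holds because $x$ has no eigenvalue.

\smallskip
\textbf{Step 1.} For the solution $e^{-\ii\omega t}Q$ we have $U(t)=e^{-\ii tT_Q}$, and \eqref{rot} reads $bU(t)=e^{-2\ii t}U(t)b$. So $b$ lowers the eigenvalues of $T_Q$ by $2$, and $b^*$ raises them by $2$. Let
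$$
\HH_j=\ker(T_Q-\omega-2j),\qquad n_j=\dim\HH_j<\infty\qquad(j\in\Z).
$$
Then $v\in\HH_0$, and $n_j=0$ for $j$ sufficiently negative. For $j\ne0$ we have $bb^*=b^*b+1$ on $\HH_j$. For such $j$, the map $b^*:\HH_j\to\HH_{j+1}$ is injective and $b:\HH_{j+1}\to\HH_j$ is onto.

The space $\mathcal K=\bigoplus_j\HH_j$ is an eigenspace of $U(\pi)$, so it reduces $b$. On $\mathcal K^\perp$ the operator $b^*$ is injective, so the index of $b$ on $\mathcal K$ is at most $1$. This index equals $\sum_j(n_j-n_{j-1})=\lim_{j\to\infty}n_j$. Hence $n_j\le1$ for $j\ge1$. Moreover $b^*\HH_0\ne0$, as otherwise $\bigoplus_{j\le0}\HH_j$ would be invariant. So $n_j=1$ for all $j\ge1$.

It follows that $b$ has index $0$ on $\mathcal K^\perp$ and is injective there. But $b$ would annihilate a lowest eigenvector of $T_Q$ in $\mathcal K^\perp$. Hence $\mathcal K=L^2$.

\smallskip
\textbf{Step 2.} Let $p_0\in\HH_1$ be a unit vector and $w=bp_0\neq0$. Normalizing the vectors $(b^*)^jp_0$ gives unit vectors $p_j\in\HH_{j+1}$ with $bp_j=\sqrt{\|w\|^2+j}\,p_{j-1}$. On $\HH_0$ we have $bb^*=w\otimes w$, and so
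\be\label{rank2}
b^*b+1=v\otimes v+w\otimes w\quad\mbox{on $\HH_0$}.
\ee
The left side is invertible. Therefore $n_0\le2$.

Let $e\in\HH_0$ be an eigenvector of $b^*b+1$ with eigenvalue $n$. By induction, $b^*b\,b^je=(n-1-j)b^je$. Since $b^je=0$ for large $j$, the number $n$ is a positive integer. The normalized vectors $b^{n-1}e,\dots,be,e$ then form a leg $e^n_0,\dots,e^n_{n-1}$ as in \eqref{model}. An orthonormal eigenbasis of $\HH_0$ gives mutually orthogonal legs. They span $\bigoplus_{j\le0}\HH_j$ by the surjectivity in Step 1.

\smallskip
\textbf{Step 3.} If $n_0=1$, call the eigenvalue $l$. Then $l=\mu+\|w\|^2>\mu$, and after adjusting phases we obtain $\mathcal M_{0,l}$.

If $n_0=2$, call the eigenvalues $k\le l$. By \eqref{rank2}, the $2\times2$ matrix $\operatorname{diag}(k,l)^{-1/2}(v,w)$ is unitary. After adjusting the phases of the two eigenvectors and of $p_0$, the vectors $v,w$ therefore have the form \eqref{model} for some $\alpha\in[0,1]$. If $\alpha\in\{0,1\}$, then one finite leg is orthogonal to $w$ and spans an invariant subspace, which is impossible. If $k=l$, we could choose the eigenbasis so that $\alpha=0$. Hence $k<l$ and $0<\alpha<1$. Finally $\mu=(1-\alpha)k+\alpha l$ and $\|w\|^2=k+l-\mu$.
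\end{proof}

\begin{lem}\label{Lschur}
The operator $X$ of $\mathcal M_{k,l}$ has an eigenvalue if and only if $H_k$ and $H_l$ have a common zero. This happens if and only if $kl$ is odd.
\end{lem}

\begin{proof}
Let $Xf=\lambda f$, where we may take $f$ with real coefficients. Put $f_j=\ip f{p_j}$ and $a_j=\sqrt{(\nu+j)/2}$. Then
\be\label{rec}
a_{j+1}f_{j+1}+a_jf_{j-1}=\lambda f_j\qquad(j\ge1).
\ee
The quantity $s_j=a_{j+1}^2(f_j^2+f_{j+1}^2)-\lambda a_{j+1}f_jf_{j+1}$ satisfies $s_j-s_{j-1}=\frac12f_j^2\ge0$. For large $j$ it is comparable to $j(f_j^2+f_{j+1}^2)$. Since $\sum f_j^2<\infty$, we get $f_j=0$ for large $j$, and then for all $j\ge0$.

The eigenvalue equation now says that $f\perp w$, and that on each finite leg $f$ is zero or an eigenvector of the truncated Hermite Jacobi matrix. For the leg of length $n$, the eigenvalues of this matrix are the zeros of $H_n$, and the eigenvectors have nonzero last entry. The first assertion follows.

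Write $H_{2j+\epsilon}(x)=x^\epsilon K_j^{(\epsilon)}(x^2)$ with $\epsilon\in\{0,1\}$. Schur \cite{Sc1,Sc2} proved that the polynomial $K_j^{(\epsilon)}$, of degree $j$, is irreducible over $\mathbb Q$ for every $j\ge1$. A common nonzero root of $H_k$ and $H_l$ would thus force $\lfloor k/2\rfloor=\lfloor l/2\rfloor$. But consecutive Hermite polynomials have no common zero. Finally, $H_n(0)=0$ exactly when $n$ is odd.
\end{proof}

\subsection*{Proof of Theorem \ref{T2}}
\textbf{Step 1: The list.} By Proposition \ref{Pmodel} and Lemma \ref{Lschur}, the triple of a soliton is some $\mathcal M_{k,l}$ with $kl$ even. By Proposition \ref{Prec}, this determines the soliton up to phase.

Conversely, let $kl$ be even. Then $\mathcal M_{k,l}$ is equivalent to the triple of some $Q\in\Sigma$. Give $e^n_j$ the degree $j-n+1$ and $p_j$ the degree $j+1$. The vector $v$ has degree $0$, and $b$ lowers degrees by one. So replacing $b$ by $e^{-2\ii t}b$ yields an equivalent triple. By \eqref{rot} and Proposition \ref{Prec}, the solution with datum $Q$ is $c(t)Q$ with $|c(t)|=1$. Then $T_{\psi(t)}=T_Q$ and $e^{-\ii tT_Q}Q=c(t)Q$, so $Q$ is a soliton. Its energy is
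$$
2\pi\|bv\|^2=2\pi\big((1-\alpha)k^2+\alpha l^2-\mu\big)=2\pi\big((k+l-1)\mu-kl\big).
$$

\textbf{Step 2: The formula.} We regard the basis vectors as functions in $L^2$, on which $X$ acts as $x$. Put $w_n=\ip w{e^n_{n-1}}$. The Hermite recursion along a finite leg, together with $H_n'=2nH_{n-1}$, gives
\be\label{leg}
e^n_{n-1}=\frac{w_n}{\sqrt2\,n}\,\frac{H_n'}{H_n}\,p_0,\qquad\mbox{hence}\qquad
|Q|^2=\pi\alpha(1-\alpha)\Big(\frac{H_k'}{H_k}-\frac{H_l'}{H_l}\Big)^2|p_0|^2 .
\ee
We have $|p_0|^2=\frac1\pi\Im G(\cdot+\ii0)$, where $G(z)=\ip{(X-z)^{-1}p_0}{p_0}$. To compute $G$, note that
$$
F_s'=\ii F_{s+1},\qquad zF_s=\ii sF_{s-1}-\tfrac\ii2F_{s+1}\quad(s>0).
$$
So $y_j=(-\ii)^j\big(2^j\Gamma(\nu+j+1)\big)^{-1/2}F_{\nu+j}(z)$ solves \eqref{rec} with $\lambda=z$, and $a_1y_1/y_0=-F_\nu'/(2F_\nu)$. For fixed $z$ with $\Im z>0$ and large $s$, we have $|F_s(z)|\lesssim F_{s-2}(0)=2^{s-2}\Gamma(\frac{s-1}2)$. Hence $|y_j|\lesssim j^{-5/4}$.

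The coefficients of $(X-z)^{-1}p_0$ on the infinite leg are therefore proportional to $y_j$. On the finite legs they obey the recursion leading to \eqref{leg}, with $z$ in place of $x$. The equation at $p_0$ gives
$$
G=-\frac2\Theta,\qquad\Theta=2z+\frac{F_\nu'}{F_\nu}-\alpha\frac{H_k'}{H_k}-(1-\alpha)\frac{H_l'}{H_l}.
$$
Since $F_\nu''+2zF_\nu'+2(\nu+1)F_\nu=0$, we have on the real line
\be\label{wron}
|F_\nu|^2\Im\Theta=\Im(F_\nu'\overline{F_\nu})=F_\nu(0)F_{\nu+1}(0)\,e^{-x^2}=2^{\nu+1}\sqrt\pi\,\Gamma(\nu+1)\,e^{-x^2}.
\ee
Inserting $|p_0|^2=\frac2\pi\Im\Theta/|\Theta|^2$ into \eqref{leg} yields $|Q|=|Q_{k,l}|$. The denominator in \eqref{Q} is $|H_kH_lF_\nu\Theta|$. By \eqref{wron}, it is nonzero where $H_kH_l\ne0$. It is nonzero at the zeros of $H_kH_l$ as well, because they are simple. So $Q_{k,l}$ is smooth.

The real and imaginary parts of $Q\in\Sigma^2$ solve the same real linear equation \eqref{sol}. Their Wronskian is constant and integrable, hence zero. So $Q$ is real up to a constant phase, and its zeros are simple. It follows that $Q=Q_{k,l}$ up to phase.

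\smallskip
\textbf{Step 3: The frequency.} As $x\to+\infty$, we have the standard expansion $F_s(x)=\Gamma(s+1)(-\ii x)^{-s-1}(1+O(x^{-2}))$. It can be differentiated, since $F_s'=\ii F_{s+1}$. From \eqref{Q} we obtain
$$
(\log|Q|)'=-x+\frac{\nu-1}x+o(x^{-1}),\qquad(\log|Q|)''=-1+o(1).
$$
Thus $Q''/Q=x^2-(2\nu-1)+o(1)$. The nonlinear potential in \eqref{sol} lies in $H^1$ and tends to zero, so $\omega=2\nu-1$. This proves \eqref{omE}. As $\omega$ and $\EE$ determine $k+l$ and $kl$, different pairs give different solitons. \hfill$\Box$

\section{Ground States and Linearization}

\subsection{Trace Formulas}
Let $\psi\in\Sigma$, and let $0=\lambda_0\le\lambda_1\le\dots$ be the eigenvalues of $N=b^*b$. Since $b$ has index $1$, the eigenvalues of $bb^*=N+1-v\otimes v$ are $\lambda_1,\lambda_2,\dots$. We put
$$
d_n=\lambda_n+1,\qquad\gamma_n=d_n-\lambda_{n+1},\qquad\mbox{so that}\quad\lambda_n=n-\sum_{j<n}\gamma_j .
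$$

\begin{lem}\label{Ltrace}
We have $\gamma_n\ge0$ and $\gamma_n+\gamma_{n+1}\le1$ for all $n$. Moreover,
\be\label{trace}
M=2\pi\sum_n\gamma_n,\qquad\EE=2\pi\sum_nn\gamma_n,
\ee
\be\label{krein}
1-\ip{(N+1-z)^{-1}v}v=\prod_n\Big(1-\frac{\gamma_n}{d_n-z}\Big).
\ee
\end{lem}

\begin{proof}
The inequalities express the interlacing $\lambda_{n+1}\le d_n\le\lambda_{n+2}$ under a rank-one perturbation. By Krein's theorem \cite[Chapter 8]{Ya}, the left side of \eqref{krein} equals $\exp\big(-\int\frac{\xi(\lambda)}{\lambda-z}d\lambda\big)$, where $\int\xi=\|v\|^2$ and $\xi$ is the difference of the eigenvalue counting functions of $bb^*$ and $N+1$. Here $\xi=\sum_n\mathbf 1_{(\lambda_{n+1},d_n)}$. This gives \eqref{krein} and $\sum\gamma_n=\mu$.

Now take logarithms and compare the terms of order $z^{-2}$ as $z\to-\infty$. By monotone convergence, $\int\lambda\xi\,d\lambda=\|bv\|^2+\mu-\frac12\mu^2$. On the other hand,
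$$
\int\lambda\xi\,d\lambda=\sum_n\gamma_n\big(d_n-\tfrac12\gamma_n\big)=\sum_n(n+1)\gamma_n-\tfrac12\mu^2 .
$$
Hence $\|bv\|^2=\sum n\gamma_n$.
\end{proof}

\subsection*{Proof of Theorem \ref{T3}}
By Lemma \ref{Ltrace}, we have $\sum_{n<j}\gamma_n\le\lceil j/2\rceil$. Therefore
$$
\frac{\EE(\psi)}{2\pi}=\sum_{j\ge1}\sum_{n\ge j}\gamma_n\ge\sum_{j=1}^{2k}\big(\mu-\lceil j/2\rceil\big)=2k\mu-k(k+1).
$$
Every minimizer is a soliton by the Lagrange multiplier rule. By \eqref{omE},
\be\label{Ekl}
\frac{\EE(Q_{k',l'})}{2\pi}=\mu^2-\mu+(\mu-k')(l'-\mu).
\ee
If $\mu\notin\N$, the pair $(k,k+1)$ attains the lower bound, and all other pairs have larger energy.

Let $\mu=k\in\N$. The lower bound is $k^2-k$, while \eqref{Ekl} is at least $k^2-k+1$. It remains to show that the lower bound is the infimum. Let $Q$ be the soliton $Q_{k-1,k}$ of mass $M-\eps$. By \eqref{Q} and \eqref{wron}, it is bounded uniformly in small $\eps$ on any compact interval without zeros of $H_{k-1}H_k$. Fix a real $\chi\in C_c^\infty$ with $\|\chi\|=1$, supported in the interior of such an interval. Then $\|\chi\Hil(Q^2)\|$ is bounded. The function $\psi=Q+\ii\sqrt\eps\chi$ has mass $M$, and
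$$
A_\psi\psi=A_QQ+\tfrac\eps2\Hil(\chi^2)Q+\ii\sqrt\eps\big(a\chi+\tfrac12\Hil(Q^2+\eps\chi^2)\chi\big)=A_QQ+O(\sqrt\eps)
$$
in $L^2$. Hence $\EE(\psi)\to2\pi(k^2-k)$ as $\eps\to0$.

Finally, we show that $H_{k'}H_{l'}'-H_{k'}'H_{l'}$ has no real zero exactly when $l'=k'+1$. For $l'=k'+1$ it is positive by the Christoffel--Darboux formula. If $l'\ge k'+2$, then one of the $l'-1$ intervals between consecutive zeros of $H_{l'}$ contains no zero of $H_{k'}$, and $H_{l'}/H_{k'}$ has a critical point there. \hfill$\Box$

\subsection{Construction of the Coordinates and Proof of Theorem \ref{T4}}
Let $\mathcal B=\{\psi\in\Sigma:M(\psi)<2\pi\}$. On $\mathcal B$ we have $\sum\gamma_n=\mu<1$, and so
\be\label{gap}
\lambda_{n+1}-\lambda_n\ge1-\mu,\qquad\lambda_{n+1}\le d_n<\lambda_{n+2}.
\ee

\textbf{Step 1: Definition.} Let $f_n$ be unit eigenvectors of $N$, and put $v_n=\ip v{f_n}$. Taking residues in \eqref{krein} gives
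\be\label{kappa}
|v_n|^2=\gamma_n\kappa_n,\qquad\kappa_n=\prod_{j\ne n}\Big(1-\frac{\gamma_j}{d_j-d_n}\Big),\qquad0<\kappa_n\le e^{\mu/(1-\mu)} .
\ee
The vector $g_n=bf_{n+1}/\sqrt{\lambda_{n+1}}$ is a unit eigenvector of $N+1-v\otimes v$ for the simple eigenvalue $\lambda_{n+1}$. If $\gamma_n=0$, then $v_n=0$ and $g_n$ is a multiple of $f_n$. If $\gamma_n>0$, then $g_n$ is a multiple of $(N+1-\lambda_{n+1})^{-1}v$, whose $n$-th coefficient is $v_n/\gamma_n\neq0$. In both cases $\ip{g_n}{f_n}\ne0$. So once $f_0$ is chosen, the phases of all $f_n$ are fixed by requiring
\be\label{norm}
\ip{bf_{n+1}}{f_n}>0\qquad(n\ge0).
\ee
The line $\ker b$ depends continuously on $V_\psi$ in operator norm, and the set $\{V_\psi:\psi\in\mathcal B\}$ is star-shaped. Hence we can choose $f_0$ as a continuous function of $V_\psi$. We define
$$
\Phi_0(\psi)=(\zeta_n)_{n\ge0},\qquad\zeta_n=\ip\psi{f_n}/\sqrt{\kappa_n}.
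$$
Then $|\zeta_n|^2=2\pi\gamma_n$, so \eqref{trace} gives the formulas for $M$ and $\EE$. Also $\Phi_0(e^{\ii\theta}\psi)=e^{\ii\theta}\Phi_0(\psi)$.

\smallskip
\textbf{Step 2: Bijectivity.} The sequence $\zeta$ determines in turn $\gamma_n$, $\lambda_n$, $\kappa_n$ and $v_n$. It then determines $g_n$ in the basis $(f_j)$, as the unit eigenvector of $\operatorname{diag}(d_j)-v\otimes v$ for $\lambda_{n+1}$ with positive $n$-th entry. Finally it determines $b$, through
\be\label{bdef}
bf_0=0,\qquad bf_{n+1}=\sqrt{\lambda_{n+1}}\,g_n .
\ee
So $\zeta$ determines $\psi$ up to phase by Proposition \ref{Prec}. By equivariance, $\Phi_0$ is injective.

Conversely, let $\zeta\in\mathfrak h$ with $\sum|\zeta_n|^2=2\pi\mu<2\pi$. Define $\gamma_n,\lambda_n,d_n,\kappa_n,v_n$ by the formulas above, and let $(f_n)$ be the standard basis of $\ell^2$. Then \eqref{gap} and \eqref{kappa} hold, so $\sum(1+n)|v_n|^2<\infty$. Expanding the finite products into partial fractions and using dominated convergence, we obtain \eqref{krein} with $N=\operatorname{diag}(\lambda_n)$. Letting $z\to-\infty$ gives $\|v\|^2=\mu$.

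The eigenvalues of $N+1-v\otimes v$ are the $d_n$ with $v_n=0$ and the zeros of \eqref{krein}. These are exactly the numbers $\lambda_{n+1}$, and they are simple. So we can define the orthonormal basis $(g_n)$ as before, and $b$ by \eqref{bdef}. Then $b^*b=N$ and $bb^*=N+1-v\otimes v$. Hence $b$ and $b^*$ both have domain $\operatorname{dom}N^{1/2}$, and we have a triple. Its spectral measure has total mass less than $2\pi$, and thus no atom. By Proposition \ref{Prec} it comes from some $\psi\in\mathcal B$, and $\Phi_0(\psi)=\zeta$ after adjusting the phase of $\psi$.

\smallskip
\textbf{Step 3: Continuity.} Suppose that $\psi_j,\psi\in\mathcal B$ and $\psi_j\rightharpoonup\psi$ in $\Sigma$. Then $V_{\psi_j}\to V_\psi$ in norm, so each $\lambda_n$ and each $f_n$ converges. As the masses converge, $(\gamma_n)$ converges in $\ell^1$. So each $\kappa_n$ and each $\zeta_n$ converges. If $\psi_j\to\psi$ strongly, the norms in $\mathfrak h$ converge as well, by \eqref{trace}. Thus $\Phi_0$ is continuous.

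If $\Phi_0(\psi_j)\to\Phi_0(\psi)$, then $(\psi_j)$ is bounded in $\Sigma$ by Lemma \ref{Lcomp} (i). By the preceding paragraph and injectivity, $\psi$ is its only weak limit point. Lemma \ref{Lcomp} (ii) gives $\psi_j\to\psi$. Hence $\Phi_0$ is a homeomorphism.

\smallskip
\textbf{Step 4: The flow.} Let $S_t$ be the flow of \eqref{CM} on $\mathcal B$. It is jointly continuous by Step 3 of the proof of Theorem \ref{T1}. Let $\mathcal R_t$ be the flow $\zeta_n\mapsto e^{-\ii(2n+1-M/\pi)t}\zeta_n$. By \eqref{rot}, the vectors $e^{2\ii nt}U(t)f_n$ satisfy \eqref{norm} at time $t$. So for $\psi\ne0$,
$$
\Phi_0(S_t\psi)=e^{\ii\theta(t,\psi)}\,\mathcal R_t\Phi_0(\psi)
$$
with a unique continuous real function $\theta$ such that $\theta(0,\psi)=0$. This function does not depend on the phase of $\psi$, and $\theta(t+s,\psi)=\theta(t,\psi)+\theta(s,S_t\psi)$.

By \eqref{per}, both $S_\pi$ and $\mathcal R_\pi$ are multiplication by $e^{\ii(M-\pi)}$. Hence $\theta(\pi,\psi)\in2\pi\Z$, and this number is constant on the connected set $\mathcal B\setminus\{0\}$. For $\psi=Q_{0,1}$ we have $\EE=0$ and $\omega=1-M/\pi$. So only $\zeta_0$ is nonzero, and $\theta\equiv0$. It follows that $\theta(\cdot,\psi)$ is $\pi$-periodic for every $\psi$.

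The mean $\beta(\psi)=\frac1\pi\int_0^\pi\theta(s,\psi)\,ds$ therefore satisfies $\beta(S_t\psi)=\beta(\psi)-\theta(t,\psi)$. The map $\psi\mapsto e^{\ii\beta(\psi)}\psi$, with $0\mapsto0$, is a homeomorphism of $\mathcal B$. Thus $\Phi(\psi)=\Phi_0(e^{\ii\beta(\psi)}\psi)$ has all the required properties. \hfill$\Box$

\appendix
\section{Some Technical Facts}

For $\varphi,f,g\in\Sigma$, the product $g\,\overline{\Hil(\bar\varphi f)}$ lies in $\Sigma$. Hence, for $\psi\in\Sigma$ and $\dot\psi\in\Sigma^{-1}$, the formula
$$
\dot Af=\tfrac12\dot\psi\,\Hil(\bar\psi f)+\tfrac12\psi\,\Hil\big(\overline{\dot\psi}f\big)
$$
defines a bounded operator from $\Sigma$ to $\Sigma^{-1}$, which depends continuously on $(\psi,\dot\psi)$. Without the potential $x^2$, the next identity is the Lax equation of \cite{KKK}. We include a proof.

\begin{lem}\label{Llax}
Let $\psi\in\Sigma$ and $\dot\psi=-\ii T_\psi\psi$. Then $\dot A=-\ii[T_\psi,A_\psi]-2\ii A_\psi$, as maps from $\Sigma^2$ to $\Sigma^{-1}$ and from $\Sigma$ to $\Sigma^{-2}$.
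\end{lem}

\begin{proof}
By density and polarization, it suffices to test the quadratic form with Schwartz functions $\psi$ and $f$. Let $\pt_t$ denote differentiation in the direction $\dot\psi=-\ii T_\psi\psi$, $\dot f=-\ii T_\psi f$. The claim is that $\pt_t\ip{A_\psi f}f=-2\ii\ip{A_\psi f}f$, that is,
$$
\pt_t\ip{xf}f=2\ip{L_\psi f}f,\qquad\pt_t\ip{L_\psi f}f=-2\ip{xf}f .
$$
Put $g=\bar\psi f$ and $\rho=|\psi|^2$, so that $\ip{L_\psi f}f=\ip{Df}f-\frac\ii2\ip{\Hil g}g$. The first identity follows from $\pt_t\ip{xf}f=2\Im\ip{T_\psi f}{xf}$ and $[x,|D|]=-\Hil$. For the second, we have
\be\label{A1}
\pt_t\ip{Df}f=2\Re\ip{T_\psi f}{f'}=-2\ip{xf}f-\frac12\int\rho'|g|^2-2\Re\ip{\bar\psi f'}{|D|g}.
\ee
Moreover $\dot g=\ii\big((\bar\psi f'-\bar\psi'f)'-g|D|\rho+\rho|D|g\big)$. Hence
$$
\pt_t\Big(-\frac\ii2\ip{\Hil g}g\Big)=\Re\ip{\bar\psi f'-\bar\psi'f}{|D|g}+\int(\Hil\rho')\Re(g\,\Hil\bar g)+\frac12\int\rho'|\Hil g|^2 .
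$$
Since $\Re\ip{g'}{|D|g}=0$, the first term equals $2\Re\ip{\bar\psi f'}{|D|g}$. By \eqref{cot}, the second term equals $-\frac12\int\rho'(|\Hil g|^2-|g|^2)$. Adding \eqref{A1} gives the claim.
\end{proof}

\begin{lem}\label{Lloc}
Let $0\ne\psi_0\in\Sigma$, and let $r>0$ satisfy $\delta_r(\psi_0)\le\delta_*$. Then there is a solution with datum $\psi_0$ for
$|t|\le\tau:=\frac12\delta_*r\big(M(\psi_0)(E(\psi_0)+1)\big)^{-1/2}$.
\end{lem}

\begin{proof}
For $\eps>0$ consider the equation $\ii\pt_t\psi=T_0\psi+W_\eps\psi$, where $\rho=|\psi|^2$ and
$$
W_\eps=-\pt_x\Hil_\eps\rho+\tfrac14(\Hil_\eps\rho)^2-\tfrac12\Hil_\eps(\rho\,\Hil_\eps\rho).
$$
Its Hamiltonian is $E_\eps=\|\psi'+\frac12\Hil_\eps(\rho)\psi\|^2+\|x\psi\|^2$. By \eqref{cot}, the case $\eps=0$ is \eqref{CM}.

The operator $\Hil_\eps$ maps $L^1$ boundedly into every $W^{n,\infty}$. So the nonlinearity is locally Lipschitz on each $\Sigma^n$, and it grows linearly for fixed mass. The solution $\psi^\eps$ with datum $\psi_0$ is therefore global in $\Sigma$ and conserves $M$ and $E_\eps$. As $W_\eps$ is real,
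$$
\pt_t\rho=-2\pt_x\Im\Big(\bar\psi\big(\psi'+\tfrac12\Hil_\eps(\rho)\psi\big)\Big).
$$
Test this with a $1/r$-Lipschitz cutoff which equals $1$ on $[x,x+r]$ and vanishes outside $[x-r,x+2r]$. We obtain
$\delta_r(\psi^\eps(t))\le3\delta_*+2|t|r^{-1}\sqrt{ME_\eps}$.

Since $E_\eps(\psi_0)\to E(\psi_0)$, the right side is at most $4\delta_*$ for $|t|\le\tau$ and small $\eps$. By \eqref{coer}, $\psi^\eps$ is bounded in $\Sigma$ on this interval, and then $\pt_t\psi^\eps$ is bounded in $\Sigma^{-1}$. A subsequence converges in $C([-\tau,\tau];L^2\cap L^\infty)$, and weakly in $\Sigma$ for each $t$. The potentials $W_\eps$ then converge weakly in $L^2$ to $-|D|\rho+\frac14\rho^2$. So the limit solves \eqref{CM}.
\end{proof}

\end{document}
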